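\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{n^{O(1)}}

\title{\bf Large sets of cycle systems with arbitrary cycle length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, with finitely many exceptional pairs $(m,n)$, the set of all $m$-cycles of the complete graph of order $n$ can be partitioned into $m$-cycle systems whenever a single such system exists.
\end{abstract}

\section{Introduction}

An \emph{$m$-cycle system of order $n$} is a set of $m$-cycles whose edge sets partition the edge set of the complete graph $K_n$. Alspach and Gavlas \cite{AG} and \v{S}ajna \cite{Sa} showed that, for $3\le m\le n$, such a system exists if and only if $n$ is odd and $m$ divides $\binom n2$. A \emph{large set} of $m$-cycle systems of order $n$ is a partition of the set of all $m$-cycles of $K_n$ into $m$-cycle systems. It consists of $(n-2)!/(n-m)!$ systems.

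Here we settle the existence problem for large sets of cycle systems in all but finitely many cases.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ such that, for all $n\ge n_0$ and $3\le m\le n$, there is a large set of $m$-cycle systems of order $n$ if and only if
\begin{itemize}
\item $n$ is odd; and
\item $m$ divides $\binom n2$.
\end{itemize}
\end{theorem}

Section \ref{nec} deals with necessity and Section \ref{mainproof} with sufficiency. As $n_0$ does not depend on $m$, the theorem determines all the possible orders for every cycle length $m\ge n_0$. We do not compute $n_0$ or resolve the smaller orders. Some exception is unavoidable, since there is no large set for $(m,n)=(3,7)$.

For $m=3$ the problem goes back to the nineteenth century. It was solved by Lu \cite{Lu} and Teirlinck \cite{Te}, who showed that $n=7$ is the only exception. At the other extreme, Bryant \cite{Br} solved the case $m=n$. Zhao and Kang considered systems of higher index with $m=n$ \cite{ZK1} and with $m=n-1$ \cite{ZK2}. Keevash \cite{Ke2} proved the existence of large sets of block designs with fixed block size. His general theorem also gives large sets of $m$-cycle systems when $n$ is sufficiently large in terms of $m$ (see Lemma \ref{fixed}), but this leaves a range of orders open for each $m$. We know of no earlier result that determines the possible orders for infinitely many cycle lengths.

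Our proof combines R\"odl's nibble \cite{Ro} with absorption. The scheme of a random reserve, an absorber for all its divisible subsets and a final covering step follows Delcourt and Postle \cite{DP}. Lemma \ref{absorb} is related to their fake edges and to the transformers of Barber, K\"uhn, Lo and Osthus \cite{BKLO}. We use spread distributions, in the sense of \cite{FKNP}, and obtain them by exchanging vertices between cycles, a simple instance of the switching technique of Bryant, Horsley and Maenhaut \cite{BHM}. For long cycles we rely on the Hamilton decomposition theorem of K\"uhn and Osthus \cite{KO}, and we contract paths much as they do for exceptional vertices.

We use the following notation. The complete graph on $A$ is $K_A$, and the complete bipartite graph with parts $A$ and $B$ is $K_{A,B}$. Cycles are written $(v_1,\ldots,v_m)$, and a path with $k$ edges, or \emph{$k$-path}, is written $[v_0,\ldots,v_k]$. A graph is \emph{even} if all its degrees are even. Let $V=\{1,\ldots,n\}$, let $\cC$ be the set of $m$-cycles of $K_V$, and put $N=|\cC|$ and $t=\binom n2/m$. A \emph{system} is an $m$-cycle system on $V$, and a \emph{packing} is a set of edge-disjoint members of $\cC$. A \emph{completion} of a packing $P$ is a set $Q\subseteq\cC\setminus P$ such that $P\cup Q$ is a system. A subset of $\cC$ is \emph{partitionable} if it is a disjoint union of zero or more systems.

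We identify subsets of $\cC$ with their characteristic vectors in $\Z^{\cC}$. We write $\|z\|$ for the $\ell_1$-norm, and $f(S)$ for the sum of a function $f$ over a set $S$. Let $\partial:\Z^{\cC}\to\Z^{E(K_V)}$ be the linear map taking each cycle to the sum of its edges. A vector $z$ is \emph{balanced} if $\partial z$ is constant. Thus $\cC$ and all partitionable sets are balanced.

Besides the Chernoff--Bernstein bounds, we use three standard probabilistic tools.
\begin{itemize}
\item \emph{Freedman's inequality} \cite{Fr}. Suppose a martingale has increments of absolute value at most $J$ and conditional variances summing to at most $W$. Then it ever moves distance $x$ from its initial value with probability at most $2\exp(-x^2/(2W+2Jx))$.
\item \emph{Janson's inequality} \cite{JLR}. Let $R$ be a binomial random set and let $Y$ be a nonnegative linear combination of indicators of events $T\subseteq R$. Then $\Pr(Y\le\E Y/2)\le\exp(-(\E Y)^2/(8\Delta))$, where $\Delta$ is the sum of the expected products of the ordered pairs of terms whose sets intersect.
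\item \emph{The local lemma} \cite{MR}. Finitely many events determined by independent variables can all be avoided if, for each event, the events sharing a variable with it (including itself) have total probability at most $1/4$.
\end{itemize}

\section{Necessity and admissible pairs}\label{nec}

Call a pair $(m,n)$ \emph{admissible} if $3\le m\le n$, $n$ is odd and $m$ divides $\binom n2$. Counting all edges, and the edges at one vertex, shows that admissibility is necessary for the existence of a system, and hence of a large set. We record two cases in which sufficiency comes from earlier work.

\begin{lemma}[\cite{Br}]\label{ham}
For each odd $n\ge3$ there is a large set of $n$-cycle systems of order $n$.
\end{lemma}

\begin{proof}
Let $n=2r+1$. Walecki's system on $\Z_{2r}\cup\{\infty\}$ consists of the translates of $(\infty,0,1,-1,2,-2,\ldots,r)$ by $0,\ldots,r-1$. In these cycles the distance from $\infty$ to $0$ takes each value $1,\ldots,r$ once. The group of permutations fixing $\infty$ and $0$ acts regularly on the Hamilton cycles with a given distance. So the images of the system under this group form a large set.
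\end{proof}

In a hypergraph with partitioned vertex set, the \emph{index} of a set of vertices lists the sizes of its intersections with the parts. Its \emph{degree vector} lists the numbers of edges of each index that contain it.

\begin{lemma}[{\cite[Theorem 3.3]{Ke3}}]\label{keevash}
Let $H$ be a uniform hypergraph with parts $P_0,\ldots,P_k$ and let $n$ be sufficiently large in terms of $H$. Let $G$ have parts $P'_0,\ldots,P'_k$, each of size between $n/2$ and $n$, and let its edges be all sets whose index is that of an edge of $H$. Suppose the degree vector of every set in $G$ is an integer combination of degree vectors of sets of the same index in $H$. Then $G$ decomposes into copies of $H$ in which each $P_i$ is mapped into $P'_i$.
\end{lemma}

\begin{lemma}\label{fixed}
For each $m\ge3$, there is a large set of $m$-cycle systems of order $n$ for all but finitely many $n$ such that $(m,n)$ is admissible.
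\end{lemma}

\begin{proof}
Let $|P_0|=m$ and $|P_1|=\cdots=|P_{m-2}|=(m-1)!/2$. Partition $P_1\cup\cdots\cup P_{m-2}$ into transversals $Y_C$, one for each Hamilton cycle $C$ on $P_0$. The edges of $H$ are $P_0$ and the sets $e\cup Y_C$ with $e\in E(C)$. Take $P'_0=V$ and $|P'_i|=n-1-i$ for $i\ge1$.

For $j\le m$, the degree vector of a $j$-subset of $V$ is $\binom{n-j}{m-j}$ times that of a $j$-subset of $P_0$. Any other set with nonzero degree vector has $j\le2$ vertices in $V$, and its degree vector is a multiple of $(0,\binom{n-j}{2-j})$. In $H$ there is a set of the same index with degree vector $(0,m)$, $(0,2)$ or $(0,1)$, according as $j=0$, $1$ or $2$. Hence Lemma \ref{keevash} applies.

The resulting decomposition assigns each member of $\cC$ to one transversal of $P'_1,\ldots,P'_{m-2}$, and the cycles assigned to a given transversal form a system.
\end{proof}

In Sections \ref{prelim}, \ref{reduction}, \ref{shortsec} and \ref{longsec} we assume that $(m,n)$ is admissible, that $m<n$, and that $m$ is sufficiently large in terms of all the constants introduced.

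\section{Preliminary results}\label{prelim}

In this section we describe the kernel and the image of $\partial$. A \emph{trade} of \emph{size} $k$ is a vector $P-P'$, where $P$ and $P'$ are packings of $k$ cycles and $\partial P=\partial P'$. A \emph{switch} is a vector $C-C'$ with $C,C'\in\cC$ distinct. Its \emph{value} is $\partial C-\partial C'$, and its \emph{support} is the set of vertices incident with an edge lying in exactly one of $C$ and $C'$.

\begin{lemma}\label{path}
Let $F$ be a graph on $V$ with maximum degree at most $k$, let $u\ne v$, and let $W\subseteq V\setminus\{u,v\}$ with $|W|>2k$. Then some path from $u$ to $v$ has interior $W$ and uses no edge of $F$.
\end{lemma}

\begin{proof}
A graph with $r$ vertices and minimum degree at least $(r+1)/2$ is Hamilton-connected \cite{Or}. Apply this to the complement of $F$ on $W\cup\{u,v\}$.
\end{proof}

\begin{lemma}\label{relations}
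Let $z$ be a sum of at most $k$ switches, each with support of size at most $k$. If $\partial z=0$, then $z$ is a sum of $O_k(1)$ trades of size $O_k(1)$.
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded in terms of $k$. We first show that a switch with bounded support can be \emph{rerouted}, without changing its value, so that the common edges of its two cycles avoid a given graph of bounded degree. The common edges form boundedly many vertex-disjoint paths, with ends in the support and interiors outside it. Replace all but one of these by suitable $2$-paths, through distinct vertices outside the support. Use Lemma \ref{path} to replace the last by a path that restores the total length. There are enough vertices, since the total number of interior vertices is unchanged.

Suppose $C-C'$ and $D-D'$ have the same value. Reroute one of them to obtain $H-H'$ whose common edges avoid all four cycles. Then $(C+H')-(C'+H)$ and $(D+H')-(D'+H)$ are trades. So switches with the same value differ by a sum of two trades of size $2$, and we may interchange them freely.

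Write $z=\sum_i(C_i-C'_i)$. Suppose an edge $uv$ occurs positively in more than one value. Choose $i$ and $j$ such that it occurs positively in the $i$th value and negatively in the $j$th, and choose $x,y$ outside all the supports. By permuting vertices outside the $i$th support, we may assume that $C_i$ has the form $(u,v,\ldots,x,y,\ldots)$. Similarly we may assume that $C'_j$ has this form. In each of these two cycles, replace $uv$ and $xy$ by $ux$ and $vy$. This changes $z$ by the difference of two switches with the same value. It removes one occurrence of $uv$ of each sign, and introduces three new edges, each occurring once with each sign.

After boundedly many steps, each edge occurs at most once with each sign. Now reroute the switches in turn, so that the common edges of each avoid the cycles of all the others. Then the $C_i$ form a packing, as do the $C'_i$, and so the sum is a trade.
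\end{proof}

\begin{lemma}\label{lattice}
There is an absolute constant $\kappa$ for which the following hold.
\begin{itemize}
\item[{\rm(i)}] Every $z\in\Z^{\cC}$ with $\partial z=0$ is a sum of $O(n\|z\|)$ trades of size at most $\kappa/3$.
\item[{\rm(ii)}] For some $k<n^2$ there is a linear map $\chi:\Z^{\cC}\to\Z^k$ whose kernel is the set of balanced vectors, such that $\|\chi(C)\|=O(n^2)$ for each $C\in\cC$, and each unit vector is $\chi(z)$ for some $z$ with $\|z\|=O(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $e_{uv}$ for the unit vector of the edge $uv$. Let $\Gamma$ be the group of vectors in $\Z^{E(K_V)}$ with total zero and with even sum at each vertex. Let $E_0$ consist of the edge $23$ and the edges at vertex $1$. For $u<v$ with $uv\ne12$, define
\[
y_{uv}=\begin{cases}
(e_{uv}+e_{1u}-e_{1v})-(e_{23}+e_{12}-e_{13})&\text{if }uv\notin E_0,\\
2e_{uv}-2e_{12}&\text{if }uv\in E_0.
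\end{cases}
\]
These vectors lie in $\Gamma$ and are linearly independent. Given $x\in\Gamma$, subtract multiples of those of the first kind to obtain a vector supported on $E_0$. Its odd entries form an even subgraph of $E_0$ with an even number of edges, so it has no odd entries. It is therefore a combination of vectors of the second kind. Thus the $y_{uv}$ form a basis of $\Gamma$, and the coordinates of $x$ have norm $O(\|x\|)$.

For distinct $u,v,i,j$, both vectors $(e_{ui}-e_{vi})\pm(e_{uj}-e_{vj})$ are values of switches, obtained by replacing a vertex and by reversing a segment respectively. Their sum is $2e_{ui}-2e_{vi}$. Hence every vector of bounded norm with even entries and total zero is a sum of $O(1)$ such values. Modulo $2$, each $y_{uv}$ is a sum of at most two $4$-cycles. It follows that $y_{uv}=\partial z_{uv}$, where $z_{uv}$ is a sum of $O(1)$ switches with supports of size $4$.

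Fix $C_0\in\cC$ not containing the edge $45$. Since $m<n$, any cycle can be turned into $C_0$ by at most $2m$ replacements of a single vertex. So if $\partial z=0$, then $z$ is a sum of at most $2m\|z\|$ switches with supports of size $4$. By Lemma \ref{relations}, each of these differs from a combination of the $z_{uv}$ by $O(1)$ trades of size $O(1)$. The total coefficient of each $z_{uv}$ is zero, because the $y_{uv}$ are independent. This proves (i).

The image of $\partial$ has a basis consisting of $\partial C_0$ and the $y_{uv}$, and it contains the all-one vector $\mathbf 1$. The only basis vector involving $e_{45}$ is $y_{45}$. Let $\chi(z)$ list the coordinates of $\partial z-(\partial z)_{45}\mathbf 1$ with respect to the other basis vectors. This map satisfies (ii).
\end{proof}

\section{A reduction of the problem}\label{reduction}

We now reduce the construction of a large set to the construction of single systems of a special kind. Fix a sufficiently large absolute integer $\ell$, and put
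\[
a=50\ell,\qquad \theta=n^{-10\ell},\qquad \eps=n^{-3\ell/2}.
\]
\emph{The exponents hidden in the notation $\poly$ never depend on $\ell$.} Note that $1/\theta\le N\le n^n$.

A \emph{bundle} is a packing of $b\ge n^{1/4}$ cycles for which there are vertices $x_1,x'_1,\ldots,x_a,x'_a$ and disjoint $b$-sets $B_1,\ldots,B_a$, containing none of these vertices, with the following property. For each $i$, every cycle of the packing contains exactly one vertex $y$ of $B_i$, and contains the path $[x_i,y,x'_i]$. The $B_i$ are the \emph{blocks} of the bundle. We call $(m,n)$ \emph{flexible} if every packing of at most $\kappa$ cycles has a completion that is a disjoint union of bundles.

\begin{theorem}\label{reduce}
If $(m,n)$ is flexible, then $\cC$ is partitionable.
\end{theorem}

For the rest of this section we assume that $(m,n)$ is flexible.

\begin{lemma}\label{spread}
Every packing of at most $\kappa$ cycles has a random completion $Q$ such that, whenever $C\in S\subseteq\cC$,
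\[
\Pr(C\in Q)\le\theta\qquad\text{and}\qquad\Pr(S\subseteq Q)\le\theta^{|S|-1}\Pr(C\in Q).
\]
In particular, it has a completion avoiding any given set of fewer than $1/\theta$ cycles.
\end{lemma}

\begin{proof}
Take a completion made of bundles. Independently for each block, permute its vertices among the cycles of its bundle uniformly at random. The result is again a completion. Each cycle keeps $m-2a>0$ of its edges, and these identify it. The probability that $k$ given cycles arise from a bundle of size $b$ is either $0$ or $(b)_k^{-a}$, where $(b)_k=b(b-1)\cdots(b-k+1)\ge(b/e)^k$. Both bounds follow, since $(b)_k=b\,(b-1)_{k-1}$ and $(e/(b-1))^a\le\theta$.
\end{proof}

Apply a uniformly random permutation of $V$ to this random completion of the empty packing. Let $w(D)$ be $N/t$ times the probability of obtaining the system $D$, and put $w(S)=\sum_{D\supseteq S}w(D)$. Omitting braces around small sets, we have
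\begin{equation}\label{weights}
w(C)=1\quad(C\in\cC),\qquad w(S)\le\theta^{|S|-1}\quad(\emptyset\ne S\subseteq\cC).
\end{equation}
For $U\subseteq\cC$ and $0<p\le1$, define
\[
d_S(U,p)=p^{|S|-t}\sum_{S\subseteq D\subseteq U\cup S}w(D).
\]

\subsection{Absorbers}

\begin{lemma}\label{absorb}
Let $S,\Phi\subseteq\cC$, where $S$ is balanced, $|S|\le n^\ell$ and $|\Phi|\le1/(2\theta)$. Then there is a set $A\subseteq\cC\setminus(S\cup\Phi)$ with $|A|\le\poly|S|$ such that $A$ and $A\cup S$ are both partitionable.
\end{lemma}

\begin{proof}
By Lemma \ref{spread} there is a union $S'$ of $|S|/t$ disjoint systems avoiding $S\cup\Phi$. Use Lemma \ref{lattice} to write $S-S'$ as a sum of $O(n|S|)$ trades $P_i-P'_i$ of size at most $\kappa/3$, with $P_i\cap P'_i=\emptyset$. Pair off cancelling occurrences of cycles in this sum, leaving one positive occurrence of each member of $S$ and one negative occurrence of each member of $S'$.

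We treat the pairs in turn. Suppose $C\in P_i$ is paired with $C\in P'_j$. Split $C$ into paths $C^1$ and $C^2$ from $u$ to $v$, of lengths $\lfloor m/2\rfloor$ and $\lceil m/2\rceil$. Partition $V\setminus\{u,v\}$ into nearly equal sets $V_1$ and $V_2$ containing their respective interiors. For $r=1,2$, choose a path $H^r$ from $u$ to $v$ that has the same length as $C^r$, has interior in $V_r$, and avoids the edges of the current packings $P_i$ and $P_j$. By choosing the first $a$ interior vertices greedily and then using Lemma \ref{path}, we see that there are at least $(n/3)^a>2/\theta$ choices. So we may require that $H^r$ lies in no member of $S\cup S'\cup\Phi$ and in no cycle created earlier.

Put $H=H^1\cup H^2$, $E_1=C^1\cup H^2$ and $E_2=H^1\cup C^2$. These are three new members of $\cC$, and $\partial E_1+\partial E_2=\partial C+\partial H$. Replace $C$ by $E_1$ and $E_2$ in both $P_i$ and $P'_j$, and add $H$ to both $P'_i$ and $P_j$. We still have trades.

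When all pairs have been treated, each trade has size at most $\kappa$. If $W$ is the set of new cycles, then the $P_i$ partition $S\cup W$ and the $P'_i$ partition $S'\cup W$. Choose pairwise disjoint completions $Q_i$ of the $P_i$, avoiding $S\cup S'\cup W\cup\Phi$, and let $A=S'\cup W\cup\bigcup_iQ_i$. The systems $P'_i\cup Q_i$ partition $A$. The systems $P_i\cup Q_i$, together with those forming $S'$, partition $A\cup S$.
\end{proof}

A \emph{token} is a set $Z$ of $O(n^4)$ cycles such that $\chi(Z)$ is plus or minus a unit vector. Tokens with any prescribed such image exist. To see this, start from the vector $z$ given by Lemma \ref{lattice}(ii), and note that a completion $Q$ of $\{C\}$ has $\chi(Q)=-\chi(C)$. Replace each term $-C$ of $z$ by such a set $Q$, and each term $+C$ by the union of completions of the individual members of $Q$. By Lemma \ref{spread}, these completions can be chosen disjoint from one another and from any given $1/(2\theta)$ cycles.

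An \emph{absorber} for $T\subseteq\cC$ is a set $A\subseteq\cC\setminus T$ such that $A\cup S$ is partitionable for every balanced $S\subseteq T$, including $S=\emptyset$.

\begin{lemma}\label{omni}
If $|T|\le n^\ell$ and $|\Phi|\le1/(4\theta)$, then $T$ has an absorber of size at most $\poly|T|^2$ that avoids $\Phi$.
\end{lemma}

\begin{proof}
All sets below are chosen disjoint from one another and from $T\cup\Phi$. For each $C\in T$, write $\chi(C)$ as a sum of $O(n^2)$ signed unit vectors. For each term $e$, choose two tokens, with images $e$ and $-e$. Let $S_C$ be the balanced set consisting of $C$ and its tokens of the second kind. Apply Lemma \ref{absorb} to each $S_C$, and to the union of every two tokens with opposite images. Let $A$ consist of the resulting sets and all the tokens.

Let $S\subseteq T$ be balanced. The images of the tokens outside $\bigcup_{C\in S}S_C$ sum to $\chi(S)=0$, so these tokens fall into pairs with opposite images. Each such pair, and each $S_C$ with $C\in S$, is partitionable together with its set from Lemma \ref{absorb}. The other sets from that lemma are partitionable on their own.
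\end{proof}

A \emph{bank} is a balanced set $Z$ such that, for every $z\in\Z^{\cC}$ with $\|z\|\le n^7$, there is $Z'\subseteq Z$ with $Z'-z$ balanced. Taking $n^{10}$ disjoint tokens for each signed unit vector gives a bank of size $\poly$, which we fix. Its images under permutations of $V$ are also banks.

\subsection{A reserve of cycles}

We next join many absorbers together, in such a way that the unused cycles remain very evenly distributed.

\begin{lemma}\label{reserve}
There are sets $R\subseteq F\subseteq\cC$ and numbers $\rho\in[n^{-\ell}/4,n^{-\ell}]$ and $\beta\in[1/2,1]$ such that, for all distinct $C,C'\in\cC$,
\begin{itemize}
\item[{\rm(F1)}] $(F\setminus R)\cup R'$ is partitionable for every balanced $R'\subseteq R$;
\item[{\rm(F2)}] $d_C(R,\rho)\ge1/2$, \ $d_{C,C'}(R,\rho)\le3\theta$ \ and \ $\sum_{H\ne C}d_{C,H}(R,\rho)\le3t$; and
\item[{\rm(F3)}] $|d_C(\cC\setminus F,1)-\beta|\le\eps/2$.
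\end{itemize}
\end{lemma}

\begin{proof}
Take a hypercube of dimension $h$, where $n^{-\ell}N/2<2^h\le n^{-\ell}N$. Note that $h\le n^2$. We generate random subsets of $\cC$, called \emph{pieces}, in the following order.
\begin{itemize}
\item[(1)] For each vertex $v$ of the cube, include each cycle in a set $R_v$ independently with probability $1/N$. If $|R_v|>n^2$, replace $R_v$ by the empty set.
\item[(2)] For each edge of the cube, take a batch of $n^2$ images of our bank under independent uniformly random permutations of $V$.
\item[(3)] For each vertex $v$ of the cube, let $T_v$ be the union of $R_v$ and the banks on the edges at $v$. Take a batch of $n^2$ independent random absorbers for $T_v$.
\end{itemize}
To define (3), use Lemma \ref{omni} to fix, for every possible set $T$, a family of at least $1/(\poly\theta)$ disjoint absorbers of size $\poly$. Choose a uniformly random permutation $\pi$ and a uniformly random member $A$ of the family for $\pi T_v$, and take $\pi^{-1}A$.

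List the pieces in order as $Y_1,Y_2,\ldots$. Each has size $\poly$ and, conditional on the earlier pieces, contains a given cycle with probability at most $\poly\theta$. Their joint distribution is invariant under permutations of $V$. Put $\rho=1-(1-1/N)^{2^h}$. Then $\alpha=\sum_i\Pr(C\in Y_i)$ is independent of $C$, and $\alpha\le\poly\rho$.

Call two pieces \emph{near} if they depend on a common random choice, and \emph{far} otherwise. Each piece is near $\poly$ pieces, including itself, and is independent of the collection of all the others. So the pieces split into $\poly$ classes of independent pieces. Applying Bernstein's inequality in each class gives the following.
\begin{itemize}
\item[$(*)$] Fix a collection of pieces and a function $f:\cC\to[0,\poly\theta]$ with $f(\cC)\le\poly$. The sum of $f(Y_i)$ over the collection has mean at most $\poly\rho$, and lies within $\rho^2$ of its mean with probability at least $1-e^{-n^3}$.
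\end{itemize}

Call a bank or absorber \emph{faulty} if it meets an earlier piece. Let $R=\bigcup_vR_v$, and let $F$ be the union of $R$ and the banks and absorbers that are not faulty. We show that each of (F1)--(F3) holds with probability $1-o(1)$.

\medskip\noindent{\bf Property (F1).}
Fix a batch, and condition on the pieces that determine its distribution. Let $f(C)$ be the probability that a given member of the batch contains $C$. The pieces near the batch contribute at most $\poly\theta$ to $\sum_if(Y_i)$. By $(*)$, with probability at least $1-e^{-n^3}$ all the pieces preceding the batch contribute at most $1/4$. In that event each member in turn is faulty with conditional probability at most $1/2$. There are $o(2^{n^2})$ batches, so with probability $1-o(1)$ every batch has a member that is not faulty. Assume this holds.

Let $R'\subseteq R$ be balanced, and partition it into sets $R'_v\subseteq R_v$. The vectors $\chi(R'_v)$ sum to zero and have entries $O(n^4)$. Any set $X$ of at most half the vertices of the cube has at least $|X|$ edges leaving it. By the max-flow min-cut theorem, in each coordinate there is an integer flow whose net inflow at each $v$ is that coordinate of $-\chi(R'_v)$, and whose value on each edge is $O(n^4)$.

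The vector of flows along an edge from $v$ to $v'$ is $\chi(z)$ for some $z$ with $\|z\|\le n^7$. It therefore equals $\chi(Z')$ for a subset $Z'$ of a non-faulty bank $Z$ on that edge. Give $Z'$ to $v'$ and $Z\setminus Z'$ to $v$. Give every other non-faulty bank wholly to one end of its edge, and give $R'_v$ to $v$. Each $v$ now holds a balanced subset of $T_v$, which is partitionable together with one non-faulty absorber at $v$. The other non-faulty absorbers are partitionable on their own. This proves (F1).

\medskip\noindent{\bf Property (F2).}
With probability $1-o(1)$ no set is replaced in (1), so we may treat $R$ as a binomial random set of density $\rho$. By \eqref{weights}, each quantity in (F2) has the form
\[
Y=\sum_{|T|\le t}c_T\rho^{-|T|}\mathbf 1_{T\subseteq R},\qquad\text{where } c_T\ge0\text{ and }\sum_{T\supseteq S}c_T\le W\theta^{|S|}\text{ for all }S.
\]
Here $W=1$, $\theta$ and $t$ respectively. In the first case $\E Y=1$, and Janson's inequality applies with $\Delta\le(1+\theta/\rho)^t-1\le2t\theta/\rho$.

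For the upper bounds, let $J\subseteq\cC$ with $|J|\le tn^3$. Then
\[
\E(Y\mid J\subseteq R)=\sum_Tc_T\rho^{-|T\cap J|}\le W(1+\theta/\rho)^{|J|}\le3W/2.
\]
Hence $\E Y^k\le(3W/2)^k$ for $k=n^3$, and $\Pr(Y>3W)\le2^{-n^3}$. A union bound gives (F2).

\medskip\noindent{\bf Property (F3).}
Fix $C$. Put $f(H)=w(C,H)$ for $H\ne C$, and $f(C)=0$. Define
\[
X_{ij}=f(Y_i)\,\mathbf 1_{i\ne j,\ Y_i\cap Y_j\ne\emptyset}+\sum_{H\in Y_i,\ H'\in Y_j}w(C,H,H'),\qquad X=\sum_{i,j}X_{ij},
\]
where $C$, $H$ and $H'$ are required to be distinct. The number $1-d_C(\cC\setminus F,1)$ is the weight of the systems through $C$ that meet $F\setminus\{C\}$. A piece meeting no other piece lies in $F$, so the Bonferroni inequalities give
\begin{equation}\label{bonf}
\sum_if(Y_i)-X\le1-d_C(\cC\setminus F,1)\le\sum_if(Y_i).
\end{equation}

We always have $X_{ij}\le\poly\theta$. Since $\sum_{H'}w(C,H,H')\le tf(H)$, we also have
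\begin{equation}\label{far}
\sum_{j\text{ far from }i}\E(X_{ij}\mid Y_i)\le\poly\rho f(Y_i),\qquad
\sum_{j\text{ far from }i}\E(X_{ij}+X_{ji}\mid Y_i)\le\poly\theta.
\end{equation}
So far pairs contribute at most $\poly\rho^2$ to $\E X$. For a near pair, symmetry shows that $\E X_{ij}$ does not depend on $C$, and we average over $C$. Distinct pieces meet with probability at most $\poly\theta$, and $\sum_{C\ne H}w(C,H)\le t$ and $\sum_{C\ne H,H'}w(C,H,H')\le t\theta$. Hence $\E X_{ij}\le\poly\theta/N$. There are at most $\poly N$ near pairs, so $\E X\le\poly\rho^2$.

Let $\Pi$ be a product of fewer than $n^3$ of the $X_{ij}$. Let $J$ index the pieces near those occurring in $\Pi$, and let $J'$ index the pieces near those in $J$. Thus $|J'|\le\poly$. We split $\E(\Pi X)$ into three parts.
\begin{itemize}
\item The terms with $i,j\notin J$ contribute at most $\E\Pi\cdot\E X$, by independence.
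\item Those with one index in $J$ and the other outside $J'$ contribute at most $\poly\theta\,\E\Pi$, by independence and \eqref{far}.
\item The others have $i,j\in J'$, and contribute at most $\poly\theta\,\E\Pi$.
\end{itemize}
By induction, $\E X^k\le(\poly\rho^2)^k$ for $k=n^3$. Therefore $X\le\poly\rho^2$ with probability at least $1-2^{-n^3}$. As $\poly\rho^2=o(\eps)$, (F3) follows from \eqref{bonf}, $(*)$ and a union bound, with $\beta=1-(t-1)\alpha$.
\end{proof}

\subsection{The remaining cycles}

\begin{lemma}\label{nibble}
Let $U\subseteq\cC$ and $\beta\in[1/2,1]$, with $|d_C(U,1)-\beta|\le\eps/2$ for all $C\in\cC$. Given at most $N$ functions $f:\cC\to[0,1]$, there is a set $L\subseteq U$ such that $U\setminus L$ is partitionable and $f(L)\le2n^{10}(\eps f(\cC)+1)$ for each of them.
\end{lemma}

\begin{proof}
Put $p_i=(1-1/N)^i$ and $I=\lceil N\log(1/\eps)\rceil$, so that $\eps/2\le p_I\le\eps$. We define random sets $U=U_0\supseteq\cdots\supseteq U_I$, writing $d_S$ for $d_S(U_i,p_i)$ at time $i$. The process is stopped if it ever violates
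\begin{equation}\label{good}
|d_C-\beta|\le\eps\quad(C\in\cC),\qquad d_S\le2\theta^{|S|-1}\quad(1\le|S|\le t).
\end{equation}
Otherwise at most one of the following mutually exclusive moves is made.
\begin{itemize}
\item Each system $D\subseteq U_i$ is removed with probability $w(D)p_i^{1-t}/((\beta+\eps)N)$.
\item Each cycle $C\in U_i$ is \emph{discarded} with probability $(1-d_C/(\beta+\eps))/N\le4\eps/N$.
\end{itemize}
Each member of $U_i$ leaves with probability exactly $1/N$, so these probabilities sum to at most $1$. Two given members both leave with probability $O(\theta/(\eps N))$. Hence $k\le t$ given members all survive with probability $(1-1/N)^k(1+O(t^2\theta/(\eps N)))$.

Fix $S$ and consider $Y=\theta^{1-|S|}d_S$. Its expected change in one step is $O(t^2\theta/(\eps N))$, so its total drift is $o(\eps)$. In one step it increases by $O(t/N)$ at most, and so its expected absolute change is $O(t/N)$. The departure of a cycle $C\notin S$ removes terms of total $d_{S\cup\{C\}}/p_i$ from $d_S$. Thus $Y$ decreases by $O(t\theta/\eps)$ at most, and its conditional variances sum to at most $\poly\theta/\eps$. By Freedman's inequality, $Y$ stays within $\eps/2$ of its initial value except with probability $\exp(-\eps^3/(\poly\theta))\le e^{-n^5}$. There are at most $e^{n^4}$ sets $S$. So with probability $1-o(1)$, \eqref{good} holds throughout.

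Let $L$ consist of $U_I$ and the discarded cycles. Fix $f$ and put $x=n^{10}(\eps f(\cC)+1)$. The sum of $f$ over the discarded cycles has increments in $[0,1]$, whose conditional means sum to at most $n\eps f(\cC)$. Also $M_i=(p_I/p_i)f(U_i)$ is a martingale with $M_0\le\eps f(\cC)$. Its increments are $O(t)$ and have expected absolute value $O(M_i/N)$. Until it exceeds $x$, its conditional variances therefore sum to $O(tx\log(1/\eps))$. By Freedman's inequality, each of these two quantities exceeds $x$ with probability at most $e^{-n^3}$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduce}]
Take $R$ and $F$ from Lemma \ref{reserve}. For $H\in R$, let $f_H(C)=d_{C,H}(R,\rho)/(3\theta)$ for $C\ne H$, and let $f_H(H)=0$. Apply Lemma \ref{nibble} to $\cC\setminus F$ and these functions, obtaining a set $L$.

Independently for each $C\in L$, choose a system $D_C$ with $C\in D_C\subseteq R\cup\{C\}$, with probability proportional to its weight. By (F2), for each $H\in R$,
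\[
\sum_{C\in L}\Pr(H\in D_C)=\sum_{C\in L}\frac{d_{C,H}(R,\rho)}{\rho\,d_C(R,\rho)}
\le\frac{6\theta f_H(L)}{\rho}\le\frac{12n^{10}(\eps t+\theta)}{\rho}\le\frac1{8t}.
\]
So for each $C$, the events $D_C\cap D_{C'}\ne\emptyset$ with $C'\ne C$ have total probability at most $1/8$. By the local lemma, the $D_C$ can be chosen pairwise disjoint.

We have now partitioned everything into systems except $(F\setminus R)\cup R'$, for some $R'\subseteq R$. This remaining set is balanced because $\cC$ is, and $F\setminus R$ is balanced by (F1). So $R'$ is balanced, and (F1) completes the partition.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

It remains to establish flexibility. Fix a sufficiently small absolute constant $c>0$. The next two lemmas are proved in Sections \ref{shortsec} and \ref{longsec}.

\begin{lemma}\label{short}
If $(m,n)$ is admissible, $m$ is sufficiently large and $m\le cn$, then $(m,n)$ is flexible.
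\end{lemma}

\begin{lemma}\label{long}
If $(m,n)$ is admissible, $m$ is sufficiently large and $cn<m<n$, then $(m,n)$ is flexible.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity was noted in Section \ref{nec}. By Theorem \ref{reduce} and Lemmas \ref{ham}, \ref{short} and \ref{long}, there is an absolute constant $m_0$ such that a large set exists for every admissible pair with $m\ge m_0$. By Lemma \ref{fixed}, each of the finitely many smaller values of $m$ has only finitely many exceptional orders.
\end{proof}

\section{The case of short cycles}\label{shortsec}

In this section we prove Lemma \ref{short}, so we assume $m\le cn$. Let $b$ be the least odd integer with $b\ge n^{1/4}$, let $s$ be the largest odd multiple of $b$ with $10s\le0.999n$, and put $u=n-10s$. Then $u$ is odd and $s/100\le u\le s/99$.

\begin{lemma}\label{site}
Let $A,A',Z,U$ be disjoint sets of sizes $s,s,4s,u$, let $J$ be an even graph on $U$ with at least $u^2/20$ edges, and let $G=K_{A\cup A'}\cup K_{A\cup A',\,Z\cup U}\cup J$. If $ms$ divides $|E(G)|$, then $G$ has a decomposition into $m$-cycles that is a disjoint union of bundles.
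\end{lemma}

\begin{proof}
For $X,X'\in\{A,A'\}$, a \emph{class from $X$ to $X'$} is a set of $s$ edge-disjoint paths of equal length, one starting at each vertex of $X$ and one ending at each vertex of $X'$. We first decompose $G-Z$ into classes.

Label each of $A$ and $A'$ by $\Z_s$ and group edges by their differences. This splits $K_A$ into $(s-1)/2$ classes from $A$ to $A$, splits $K_{A'}$ similarly, and splits $K_{A,A'}$ into $s$ classes from $A$ to $A'$.

The divisibility hypothesis implies that $|E(J)|=ks$ for an integer $k$, and $u/2000\le k\le u/100$. Split each vertex of $J$ into $O(1)$ vertices of degree less than $k$. By Vizing's theorem the resulting graph has a proper $k$-edge-colouring, and its colour classes can be made equal in size by exchanges along alternating paths \cite{Mc}. So $E(J)$ splits into $k$ sets of size $s$, each with maximum degree $O(1)$. Give $J$ an Eulerian orientation and regard its edges as $1$-paths.

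Next, list $s-\deg_J(v)/2$ consecutive copies of the $0$-path $[v]$ for each $v\in U$, and deal them cyclically into $u-k$ sets of size $s$. We now have $u$ sets of $s$ paths in $U$. Each vertex of $U$ starts $s$ paths and ends $s$ paths.

Join each set to the first vertices of its paths, with multiplicity. This gives an $s$-regular bipartite multigraph, which by K\"onig's theorem has a proper edge-colouring with colour set $A$. Extend each path at its start by its colour. Extend the paths at their ends by vertices of $A'$ in the same way. We have decomposed $K_{A\cup A',U}\cup J$ into $u$ classes from $A$ to $A'$, with paths of length $2$ or $3$. Every vertex lies on $O(1)$ paths of any one class.

We combine the classes and the vertices of $Z$ into sequences, called \emph{beads}, of three forms.
\begin{itemize}
\item[(a)] A class from $A$ to $A'$, followed by a vertex of $Z$.
\item[(b)] A class of edges of $K_A$, a vertex of $Z$, a class of edges of $K_{A'}$, and a vertex of $Z$.
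\item[(c)] The class of $0$-paths in $A$, a vertex of $Z$, the class of $0$-paths in $A'$, and a vertex of $Z$.
\end{itemize}
We make $s+u$, $(s-1)/2$ and $s-(u-1)/2$ beads of these forms respectively, using each class of the decomposition and each vertex of $Z$ once. The \emph{weight} of a bead is the sum of the path lengths of its classes, plus $2$ for each of its vertices of $Z$. Beads of form (a) have weight $3$, $4$ or $5$, and $s$ of them have weight $3$. Those of forms (b) and (c) have weights $6$ and $4$. The total weight is $|E(G)|/s\le11s$.

Distribute the beads among $|E(G)|/(ms)$ groups, sharing each of these five kinds as evenly as possible. Each group has weight within $22$ of $m$, and has at least $m/12$ beads of weight $3$ and at least $m/12$ of form (c). Repeatedly exchange a bead of form (c) in a group that is too heavy with a bead of weight $3$ in a group that is too light. After at most $22$ exchanges per group, every group has weight $m$ and at least $a$ beads of form (c).

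Arrange the beads of a group cyclically. We obtain $s$ closed trails of length $m$ by giving each trail all the group's vertices of $Z$ and one path from each class, using every path once. Each vertex of $Z$ lies between a class ending in one of $A,A'$ and a class starting in the other. So the trails of all the groups decompose $G$. It remains to allocate the paths so that the trails are cycles and form bundles.

Divide the $s$ trails into sets of size $b$, and divide $A$ into sets of size $b$, indexing both families by $\Z_{s/b}$. Choose $a$ beads of form (c). In the $i$th of these, allocate the $(j+i)$th subset of $A$ to the $j$th set of trails, and declare that whole subset \emph{occupied} for each of those trails.

Allocate the other classes in turn. A trail may receive a path only if none of its vertices is occupied for that trail, and these vertices then become occupied. At any time, each trail has $O(m+ab)$ occupied vertices, and each vertex of $A\cup A'\cup U$ is occupied for $O(m+ab)$ trails. As $c$ is small, the bipartite graph of permitted allocations has minimum degree at least $s/2$, and so it has a perfect matching. The resulting trails are cycles, and each set of $b$ of them is a bundle.
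\end{proof}

\begin{proof}[Proof of Lemma \ref{short}]
Let $P$ be a packing of at most $\kappa$ cycles, and choose a $u$-set $U$ containing all their vertices. Choose $t_0\in[s,2s)$ with $t_0\equiv t-|P|\pmod s$. We first add $t_0$ cycles inside $U$, in bundles of sizes between $b$ and $2b$.

At most $cn^2$ edges are used in this step. So whenever we start a bundle, at most $u/100$ vertices are incident with $u/100$ or more used edges, and we avoid them. While we build the bundle, the unused edges on the other vertices form a graph of minimum degree at least $0.97u$. In this graph choose vertices $x_0,\ldots,x_a$ and disjoint blocks $B_i$ of other common neighbours of $x_{i-1}$ and $x_i$. Then greedily choose the required number of edge-disjoint $(m-2a)$-paths from $x_a$ to $x_0$ whose interiors avoid all these vertices. This gives a bundle.

The unused edges in $U$ now form an even graph with at least $0.49u^2$ edges. Partition $V\setminus U$ into sets $W_i$ of size $2s$, for $i\in\Z_5$. We split the unused edges in $U$ into even graphs $J_i$, each with at least $u^2/20$ edges, so that $ms$ divides the size of each graph
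\[
G_i=K_{W_i}\cup K_{W_i,\,W_{i+1}\cup W_{i+2}\cup U}\cup J_i.
\]
For $i\ne0$, choose a suitable size in $[u^2/20,u^2/20+ms)$ and build $J_i$ greedily from triangles and $4$-cycles. This is possible because more than $u^2/4$ edges always remain. Let $J_0$ be the rest. The $G_i$ partition the $m(t-|P|-t_0)$ unused edges of $K_V$, so $ms$ also divides the size of $G_0$. Now apply Lemma \ref{site} to each $G_i$.
\end{proof}

\section{The case of long cycles}\label{longsec}

In this section we prove Lemma \ref{long}. We construct the cycles from Hamilton cycles in a bounded number of digraphs, by expanding certain vertices into $2$-paths.

A digraph on $r$ vertices is a \emph{robust $(\nu,\tau)$-outexpander} if, for each vertex set $S$ with $\tau r\le|S|\le(1-\tau)r$, at least $|S|+\nu r$ vertices have at least $\nu r$ in-neighbours in $S$.

\begin{lemma}[{\cite[Theorem 1.2]{KO}}]\label{ko}
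For each $\alpha>0$ there is $\tau>0$ such that the following holds for every $\nu>0$ and all sufficiently large $r$. Every robust $(\nu,\tau)$-outexpander on $r$ vertices that is regular of degree at least $\alpha r$ decomposes into directed Hamilton cycles.
\end{lemma}

Assume $cn<m<n$, and fix a packing $P$ of at most $\kappa$ cycles. Put $\sigma=m/n$ and $d=n-m$. Since $n$ is odd and $2m$ divides $n(n-1)$, we have $d\ne1$. Also $m$ divides $d(d-1)$, and so $d\ge\sqrt m$.

Fix a prime $p$ that is large in terms of $c$, and let $q=p(p-1)$. Implied constants may depend on $c$ and $\kappa$. A subscript $p$ indicates that they may also depend on $p$ and $a$. Put
\[
k=\max(0,\lfloor dp/n\rfloor-1),\qquad d'=d-kn/p,
\]
so that $\sqrt m\le d'<2n/p$.

Partition $V$ into nearly equal \emph{parts} $V_i$, for $i\in\Z_p$. The $q$ affine permutations of $\Z_p$ will be our \emph{colours}. Choose $X\subseteq\Z_p$ of size $p-k-3=\sigma p+O(1)$ such that any three affine images of $X$ have at least $c^3p/2$ common elements. A uniformly random choice works, by the bounded differences inequality and a union bound. Choose a $3$-set $Y\subseteq\Z_p\setminus X$ and a $7$-set $X'\subseteq X$. For each colour $g$, let
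\[
X_g=\bigcup_{i\in X}V_{g(i)},\qquad Y_g=\bigcup_{i\in Y}V_{g(i)},\qquad j_g=m-|X_g|.
\]
Then $|Y_g|-j_g=d'+O_p(1)$ and $n/(2p)\le j_g\le3n/p$. Choose $j_g$ disjoint pairs of vertices in $\bigcup_{i\in X'}V_{g(i)}$, and call them the \emph{slots} of $g$. The other vertices of $X_g$ are \emph{ordinary} for $g$. For any three colours, at least $c^3n/3$ vertices are ordinary for all three.

Take $t-|P|$ \emph{labels}, one for each cycle to be constructed. Give colour $g$ to $t_g=t/q+O(1)$ of them. Put $b=\lceil n^{1/4}\rceil$, and divide the labels of each colour into \emph{groups} of sizes between $b$ and $2b$. The cycle with label $\lambda$ and colour $g$ will have vertex set $X_g\cup M_\lambda$, where $M_\lambda$ is a $j_g$-subset of $Y_g$. Each group will become a bundle.

\subsection{Choosing the $2$-paths}

\begin{lemma}\label{sets}
We can choose the sets $M_\lambda$, and $a$ disjoint blocks in $Y_g$ for each group of colour $g$, so that
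\begin{itemize}
\item[{\rm(i)}] each block has the same size as its group, and the sets $M_\lambda$ of the group meet it in distinct single vertices;
\item[{\rm(ii)}] each vertex lies in at most $b$ blocks; and
\item[{\rm(iii)}] each vertex lies in exactly $(n-1)/2$ of the sets $X_g\cup M_\lambda$ and cycles of $P$ together.
\end{itemize}
\end{lemma}

\begin{proof}
Independently for each group, choose the blocks uniformly at random and distribute their vertices at random as in (i). Complete each $M_\lambda$ with uniformly random vertices of $Y_g$ outside these blocks. A vertex lies in $O_p(1)$ blocks on average, so (ii) holds with probability $1-o(1)$.

A vertex $v$ lies outside $X_g\cup Y_g$ for a fraction $k/p$ of the colours, and lies in $Y_g$ for a fraction $3/p$. So the expected number of sets $X_g\cup M_\lambda$ missing $v$ is
\[
\frac{tk}p+\frac{3t}p\cdot\frac{d'}{3n/p}+O_p(1)=t-\frac{n-1}2+O_p(1).
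\]
The random part of this count has mean $O(d')$, and each group contributes at most $2b$. Since $b\log n=o(d')$, with probability $1-o(1)$ the error in (iii) is $o(d')$ at every vertex.

For distinct vertices $u$ and $v$, call a label $\lambda$ of colour $g$ \emph{useful} if $u\in M_\lambda$, $v\in Y_g\setminus M_\lambda$, and neither vertex lies in a block of its group. Some colour has $u,v\in Y_g$, and each of its labels is useful with probability $\Omega_p(d'/n)$. So with probability $1-o(1)$, every ordered pair has $\Omega_p(d')$ useful labels.

Fix such an outcome. While (iii) fails, some vertex $u$ occurs too often and some vertex $v$ too seldom. Replace $u$ by $v$ in $M_\lambda$ for a useful label $\lambda$. Each vertex takes part in $o(d')$ replacements, so useful labels are always available. Properties (i) and (ii) are unaffected.
\end{proof}

\begin{lemma}\label{slots}
For each label $\lambda$ of colour $g$, we can match the vertices $y\in M_\lambda$ bijectively with the slots $\{x,x'\}$ of $g$ so that
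\begin{itemize}
\item[{\rm(i)}] all the resulting paths $[x,y,x']$ are edge-disjoint from one another and from $P$; and
\item[{\rm(ii)}] within a group, all vertices of a block are matched with the same slot.
\end{itemize}
The paths use $O(n/p)$ edges at each vertex.
\end{lemma}

\begin{proof}
First give each block a slot of its colour, using each slot at most once. During this step each vertex meets $O_p(b)$ used edges. So a block must avoid $O_p(b^2)$ slots because of used edges, and $O_p(n/b)$ slots that are already taken. Both numbers are $o(j_g)$, so the step succeeds.

Now finish the labels one at a time. For two given parts, only $O(1)$ colours have one part in $Y_g$ and slots in the other. So each vertex always has $O(t/q)=O(n/p^2)$ used edges to each part. The slots of $g$ lie in seven parts, and $Y_g$ consists of three. Thus each of the $j_g-a$ remaining vertices of $M_\lambda$ is prohibited from $O(n/p^2)$ of the remaining slots, and conversely. This is less than $(j_g-a)/2$, so Hall's theorem gives the required matching. The last assertion follows by summing over the $p$ parts.
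\end{proof}

\subsection{Colouring the remaining edges}

Let $G$ be the graph of edges used neither by $P$ nor by these paths. Its minimum degree is $n-O(n/p)$. For $v\in X_g$, define the \emph{target} of $v$ in colour $g$ to be $2t_g$ if $v$ is ordinary for $g$, and $t_g$ otherwise. By Lemma \ref{sets}(iii), the targets of $v$ sum to $\deg_G(v)$. Say that $g$ is \emph{allowed} on an edge of $G$ if both ends lie in $X_g$ and at least one is ordinary for $g$.

\begin{lemma}\label{fractional}
Each edge of $G$ can be given a probability distribution on its allowed colours so that every allowed colour has probability at least $1/(4q)$, and the expected degree of each $v\in X_g$ in colour $g$ equals its target.
\end{lemma}

\begin{proof}
If $g$ is allowed on $e$, let $\omega(e,g)$ be half the number of ends of $e$ that are ordinary for $g$. Otherwise let $\omega(e,g)=0$. The affine group is $2$-transitive, so $\sum_g\omega(e,g)$ is $q(\sigma^2+O(1/p))$ if $e$ joins two parts, and $q(\sigma+O(1/p))$ if $e$ lies within a part. Start with probabilities proportional to $\omega(e,g)$. Each allowed colour then has probability at least $1/(2q)$. Since $2t_g=n/(\sigma q)+O(1)$, every expected degree is within $O(n/(pq))$ of its target.

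The errors at a vertex $v$ sum to zero. So they can be corrected by transfers of degree between colours at $v$, with each colour involved in transfers of total amount $O(n/(pq))$. To transfer an amount $x$ from $g$ to $g'$, consider the $T=\Omega(n^2)$ triangles $(v,y,z)$ of $G$ in which $y$ and $z$ are ordinary for both colours. For each such triangle, move probability $x/(2T)$ from $g$ to $g'$ on $vy$ and $vz$, and from $g'$ to $g$ on $yz$. This makes the transfer at $v$ and changes no other expected degree.

Consider the probability of one colour on one edge. Transfers at the ends of the edge change it by $O(n/(pq))\cdot O(1/n)$ in total. Transfers at other vertices change it by $n\cdot O(n/(pq))\cdot O(1/n^2)$. The total change is $O(1/(pq))$, which is less than $1/(4q)$.
\end{proof}

In each slot we shall name one vertex the \emph{entry} and the other the \emph{exit}. An edge of colour $g$ meeting a slot of $g$ will always be directed into the entry or out of the exit. Given an orientation of $G$ and a colouring with allowed colours, form a digraph $D_g$ from the arcs of colour $g$ by identifying the two vertices of each slot of $g$. It has $r_g=|X_g|-j_g=\Theta(n)$ vertices, and no loops or parallel arcs.

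\begin{lemma}\label{digraphs}
The names, colouring and orientation can be chosen so that each $D_g$ decomposes into $t_g$ directed Hamilton cycles.
\end{lemma}

\begin{proof}
Take $\tau$ from Lemma \ref{ko} with $\alpha=1/(3q)$. Colour the edges independently as in Lemma \ref{fractional}. Choose the entries, and all directions that are not forced, independently and uniformly. By Chernoff bounds, there is $\eta=\eta(p)>0$ such that the following hold with probability $1-o(1)$.
\begin{itemize}
\item[(R1)] All in-degrees and out-degrees of $D_g$ are within $n^{2/3}$ of $t_g$.
\item[(R2)] For all colours $g,g'$ and distinct $v\in X_g$ and $v'\in X_{g'}$, there are at least $\eta n$ paths $[v,y,v']$ with colours $g,g'$ in this order and with $y$ ordinary for both. If $g=g'$ and $v,v'$ are ordinary, at least $\eta n$ of them are directed from $v$ to $v'$.
\item[(R3)] If $S,T\subseteq V(D_g)$ satisfy $|S|,|T|\ge\tau r_g/2$ and $|S|+|T|\ge r_g/2$, then $D_g$ has at least $\eta n^2$ arcs from $S$ to $T$.
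\end{itemize}
For (R3), note that each vertex of the smaller set has a possible arc in the required direction with all but $O(n/p)$ vertices of the larger set. So the expected number of arcs is $\Omega_p(n^2)$, and we can take a union bound over the at most $4^n$ pairs of sets.

We now make every $D_g$ regular, changing $o(n)$ edges at each vertex. We first correct the undirected degrees. A \emph{defect} $(v,g,g')$ stands for one edge too many of colour $g$ and one too few of colour $g'$ at a vertex $v\in X_g\cap X_{g'}$. By (R1), the errors can be written as a list of defects with $O_p(n^{2/3})$ at each vertex. Every colour occurs in an even number of defects, since its degrees and its targets both have even sum.

Suppose $y$ is ordinary for $g$ and $g'$. Recolouring an edge $vy$ from $g$ to $g'$ replaces the defect $(v,g,g')$ by $(y,g',g)$. So by (R2), the defect can be moved to any other vertex $v'$ that is ordinary for both colours. It arrives as $(v',g,g')$ if we use a $2$-path, and as $(v',g',g)$ if we use a $3$-path.

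While defects remain, choose two that involve a common colour $g$. Move them to a new vertex $v'$ that is ordinary for all the colours involved, so that they arrive as $(v',g',g)$ and $(v',g,g'')$. They then combine into the single defect $(v',g',g'')$, or cancel if $g'=g''$.

This takes $O_p(n^{5/3})$ steps. When choosing new vertices, we avoid the $o(n)$ vertices already used $n^{4/5}$ times. Such a vertex is used again only to move defects that it already holds. Hence $O_p(n^{4/5})$ edges change at each vertex, and (R2) continues to supply the paths we need. Direct the recoloured edges according to the rule for slots, and otherwise arbitrarily.

The vertices of $D_g$ that come from slots now have in-degree and out-degree $t_g$. The ordinary vertices have total degree $2t_g$, and their out-degrees are $t_g+O_p(n^{4/5})$ with mean $t_g$. Repeatedly reverse a directed $2$-path through ordinary vertices, from a vertex of out-degree greater than $t_g$ to one of out-degree less than $t_g$. There are $O_p(n^{9/5})$ steps, so by (R2) we can always avoid middle vertices already used $n^{9/10}$ times. Each $D_g$ is now $t_g$-regular, and (R3) still holds with $\eta/2$ in place of $\eta$.

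Let $\nu=\min(\eta,\tau)/4$, and suppose $S$ violates robust $(\nu,\tau)$-outexpansion in $D_g$. Let $T$ be the set of vertices with fewer than $\nu r_g$ in-neighbours in $S$. Then $|T|>(1-\nu)r_g-|S|$, and there are at most $\nu n^2$ arcs from $S$ to $T$. This contradicts (R3). Since $t_g\ge r_g/(3q)$, Lemma \ref{ko} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{long}]
Assign the $t_g$ Hamilton cycles of $D_g$ to the labels of colour $g$. In the cycle with label $\lambda$, expand each slot into the $2$-path that Lemma \ref{slots} provides for $\lambda$. This gives an $m$-cycle with vertex set $X_g\cup M_\lambda$. Together these cycles use every edge outside $P$ exactly once, so they form a completion of $P$. By Lemmas \ref{sets}(i) and \ref{slots}(ii), the cycles of each group form a bundle.
\end{proof}

\end{document}
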